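\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\m}{\mathcal}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title[Smoothly generic positive entropy]{$C^\infty$-generic positive entropy of Tonelli Lagrangian flows in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a Tonelli Lagrangian on a closed manifold $M$ of dimension at least two, and let $c>e_0(L)$. We prove that there are arbitrarily $C^\infty$-small potentials $u$ for which the flow of $L-u$ has positive topological entropy on the energy level $c$, and that the positivity persists under $C^2$-small perturbations. Nothing is assumed about the closed orbits. The only manifolds left out are aspherical manifolds whose fundamental group has intermediate growth and cyclic centralizers, and we know of no such manifold. If $M$ is not aspherical, or if $c\le c_u(L)$, the entropy comes from a horseshoe. As an application, the geodesic flow of a $C^\infty$-generic Riemannian metric on any non-aspherical closed manifold has a horseshoe.
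\end{abstract}

\maketitle

\section{Introduction}

Throughout, $M$ is a closed connected manifold of dimension $n+1\ge 2$ with an auxiliary Riemannian metric, and $\pi:TM\to M$ is the projection. A smooth function $L:TM\to\R$ is called a \emph{Tonelli Lagrangian} when it is
\begin{itemize}
\item \emph{convex}: $\partial_{vv}L$ is positive definite everywhere, and
\item \emph{superlinear}: $L(x,v)/|v|\to\infty$ as $|v|\to\infty$.
\end{itemize}
Its Euler--Lagrange equation defines a complete flow on $TM$ which preserves the \emph{energy} $E_L=\partial_vL\cdot v-L$. Two energy values play a special role:
\begin{align*}
e_0(L)&=\max_{x\in M}E_L(x,0),\\
c_u(L)&=\inf\Big\{k:\ \int(L+k)\,dt\ge0\text{ on every contractible closed curve}\Big\}.
\end{align*}
One has $e_0(L)\le c_u(L)$. If $c>e_0(L)$, each ray from the origin of $T_xM$ meets the compact level $E_L^{-1}(c)$ exactly once.

Following R.~Ma\~n\'e \cite{Mane}, we perturb $L$ to $L-u$, where $u:M\to\R$ is a smooth function, called a \emph{potential}. We write $h_{top}(L,c)$ for the topological entropy of the flow on $E_L^{-1}(c)$. We say that $L$ has a \emph{horseshoe with energy $c$} if this level contains a hyperbolic closed orbit with a transverse homoclinic orbit. A horseshoe persists under $C^2$-small perturbations. It forces positive entropy and exponential growth of the number of closed orbits.

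\smallskip

For geodesic flows on $S^2$, G.~Contreras and G.~Paternain \cite{CP} proved that horseshoes are $C^2$-dense, and G.~Knieper and H.~Weiss \cite{KW} proved $C^\infty$-density in positive curvature. V.~Colin, P.~Dehornoy, U.~Hryniewicz and A.~Rechtman \cite{CDHR} obtained $C^\infty$-generic positive entropy for Reeb flows on $3$-manifolds. These $C^\infty$ results use surfaces of section. In higher dimensions, Contreras \cite{C10} obtained horseshoes for geodesic flows by $C^2$-small perturbations. Contreras and M.~Mazzucchelli \cite{CM} showed that a $C^\infty$-small perturbation suffices when there is a closed geodesic that is minimal in the sense of Aubry--Mather theory.

For Tonelli Lagrangians, Contreras, J.~A.~G.~Miranda and L.~G.~Perona \cite{CMP} proved that positive entropy on a level $c>e_0(L)$ is obtained by a $C^2$-small potential when $M$ is a surface. In higher dimensions they need either a non-hyperbolic closed orbit, or infinitely many closed orbits and a generic condition on the curvature. The non-hyperbolic case works in the $C^\infty$-topology, and we shall use it.

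\begin{prop}[{\cite[Proposition 1 and Section 4]{CMP}}]\label{nonhyp}
If $c>e_0(L)$ and $E_L^{-1}(c)$ contains a non-hyperbolic closed orbit, then there are arbitrarily $C^\infty$-small potentials $u$ such that $L-u$ has a horseshoe with energy $c$.
\end{prop}

The statement in \cite{CMP} is about entropy, and its proof produces the transverse homoclinic orbit. It rests on \cite{CaM,RR,C10}; see also \cite{AB,Be}, which correct and complete \cite{RR}.

\smallskip

The remaining case, in which all closed orbits are robustly hyperbolic, is handled in \cite{C10,CMP} with Franks' lemma, which confines the argument to the $C^2$-topology. We treat it by a variational method. Recall that $M$ is \emph{aspherical} if its universal cover $\tilde M$ is contractible. Our main result is the following.

\begin{thm}\label{main}
Let $L:TM\to\R$ be a Tonelli Lagrangian and $c>e_0(L)$. Suppose that at least one of the following holds:
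\begin{itemize}
\item[(a)] $c\le c_u(L)$;
\item[(b)] $M$ is not aspherical;
\item[(c)] some non-trivial element of $\pi_1(M)$ has a non-cyclic centralizer.
\end{itemize}
Then there are arbitrarily $C^\infty$-small potentials $u$ such that $L-u$ has a horseshoe with energy $c$.
\end{thm}

Call $M$ \emph{exceptional} if it is aspherical, all non-trivial elements of $\pi_1(M)$ have cyclic centralizers, and $\pi_1(M)$ has intermediate growth (neither polynomial nor exponential).

\begin{thm}\label{entropy}
Let $M$ be non-exceptional, $L:TM\to\R$ a Tonelli Lagrangian and $c\in\R$. In the space of potentials $u$ with $e_0(L-u)<c$, the condition $h_{top}(L-u,c)>0$ holds on a $C^2$-open and $C^\infty$-dense set.
\end{thm}

Compared with \cite{CMP}, the perturbation is $C^\infty$-small rather than $C^2$-small, the dimension is arbitrary, and there is no hypothesis on the closed orbits or on the curvature.

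We have not been able to treat exceptional manifolds when $c>c_u(L)$. There are none in dimension at most three, by geometrization. An example in higher dimension would give a finitely presented group of intermediate growth, whose existence is an old problem (see \cite{Gri}), still open as far as we know. We make no claim for energies below $e_0(L)$, nor about the hyperbolicity of the closure of the periodic orbits, which is also studied in \cite{CMP}.

By Maupertuis' principle, the flow of $\frac12g(v,v)-u$ with energy $\frac12$ is a time change of the geodesic flow of $(1-2u)g$. Hence we obtain:

\begin{cor}\label{riem}
If $M$ is not exceptional, the geodesic flow has positive topological entropy for a $C^2$-open set of Riemannian metrics which is $C^\infty$-dense in every conformal class. Under {\rm(b)} or {\rm(c)}, these metrics can be taken with a horseshoe, so that their number of closed geodesics grows exponentially with the length.
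\end{cor}

The idea of the proof is as follows. Let $\gamma$ be a hyperbolic closed orbit, and let $w\ge0$ be a small potential vanishing exactly on $\pi(\gamma)$. The topology of the loop space forces a critical value of the action of $L+sw$, not due to $\gamma$, within a bounded distance of the action of the iterate $\gamma^k$. The derivative of such a value with respect to $s$ is the integral of $w$ along the corresponding orbit, so this integral is bounded for suitable $s$. As $k\to\infty$, these orbits converge to homoclinic or heteroclinic orbits.

The differentiation in $s$ is M.~Struwe's monotonicity argument \cite{St}, and potentials vanishing along one orbit are used in \cite{Mane,CM}. Bounded action gaps at high iterates of a hyperbolic orbit were exploited by V.~Ginzburg and B.~G\"urel \cite{GG} to find periodic orbits. To bound the gaps we use the local coefficients of \cite{AFO,BDHO}, and the homotopies of V.~Bangert \cite{Ba} and of Bangert and N.~Hingston \cite{BH}. Section~\ref{sec-hyp} adapts Hingston's mod $p$ argument for hyperbolic closed geodesics \cite{H}.

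Sections~\ref{sec-morse}, \ref{sec-near} and \ref{sec-hyp} contain the tools. The theorems are proved in Sections~\ref{sec-low} and \ref{sec-high}.

\section{Morse theory for Tonelli Lagrangians}\label{sec-morse}

\subsection{The free period action functional}
We refer to \cite{Ab,C06} for background. Fix $c>e_0(L)$. As usual, we make $L$ quadratic outside a compact subset of $TM$, chosen large enough to contain the energy levels and the curves under consideration.

Let $\Lambda=\Lambda(M)=H^1(\R/\Z,M)\times(0,\infty)$. We identify $(x,T)\in\Lambda$ with the $T$-periodic curve $z(t)=x(t/T)$. We give $\Lambda$ the complete metric which is the sum of the $H^1$-metric and $dT^2/T^2$. The circle $S^1$ acts by isometries, shifting the time. The action is
\[
S(z)=\int_0^T\big(L(z,\dot z)+c\big)\,dt .
\]
A \emph{weight} is a function
\[
W(z)=\int_0^Tw(z(t))\,dt+\psi(T),
\]
where $w\ge0$ is a potential, and $\psi$ is smooth with $\psi(0)=0$, $\psi'\ge0$ and $\psi(T)\to\infty$ as $T\to\infty$. Its \emph{size} is the supremum of $w$ and $\psi'$, which we always take finite. For $s\in[0,1]$ put $S_s=S+sW$. The critical points of $S_s$ are the closed orbits of $L+sw$ with energy $c+s\psi'(T)$. We have the following compactness property.

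\smallskip
\noindent(PS) \emph{If $\|dS_{s_j}(z_j)\|\to0$, $W(z_j)$ is bounded and $S(z_j)$ has a finite non-zero limit, then $(z_j)$ has a convergent subsequence.}
\smallskip

Indeed, the periods are bounded because $\psi\le W$. If $T_j\to0$, then $T_j\,\partial_TS_{s_j}\to0$ gives $\int|\dot z_j|^2dt\to0$, and so $S(z_j)\to0$. For periods in a compact subset of $(0,\infty)$ the statement is standard \cite{Ab,C06}.

We denote by $\gamma^k$ the $k$-th iterate of a closed orbit $\gamma$, and by $\ind$ the Morse index for the action at the energy of the orbit.

\begin{lem}\label{index}
If $\gamma$ is a hyperbolic closed orbit with energy $c>e_0(L)$, then $S^1\cdot\gamma^k$ is a non-degenerate critical circle and $\ind(\gamma^k)=k\ind(\gamma)$.
\end{lem}

\begin{proof}
Let $F(x,v)=\inf_{r>0}r\,(L(x,v/r)+c)$. Off the zero section, $F$ is smooth and positively homogeneous, with fibre Hessian positive definite transversally to the rays. The function $L+c-F$ is non-negative and vanishes on $E_L^{-1}(c)$, non-degenerately along the rays. So the second variation of $S$ is the second variation $Q$ of $\int F$ plus a positive definite form in the variation $\delta E(t)$ of the energy.

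The form $Q$ depends only on the component of the variation normal to the curve. For a given normal component, the tangential component and the variation of the period can be chosen to give any $\delta E$, uniquely up to a time shift. Hence $S$ has the index of $Q$, and its nullity is larger by one. Now $Q$ is a periodic Sturm--Liouville form whose monodromy is the linearized Poincar\'e map. This map has no eigenvalue on the unit circle, so the lemma follows from Bott's iteration formula \cite{Bott}.
\end{proof}

A hyperbolic closed orbit continues smoothly to orbits $\gamma_{c'}$ with nearby energies $c'$, of the same index. If $T(\gamma_{c'})$ is the period, then
\begin{equation}\label{deriv}
\frac{d}{dc'}\int_{\gamma_{c'}}(L+c')\,dt=T(\gamma_{c'})>0 .
\end{equation}

\subsection{A filtration that only sees bounded weight}
For $a<b$ and $t\in[0,1]$ consider the increasing family of invariant open sets
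\[
X_t=X_t(a,b)=\{S<a\}\cup\{S_t<a+t(b-a)\}.
\]
Thus $X_0=\{S<a\}$ and $X_1=\{S<a\}\cup\{S_1<b\}$. We call $z$ \emph{critical at time $t$} if
\[
dS_t(z)=0,\qquad S_t(z)=a+t(b-a),\qquad W(z)\le b-a .
\]
Let $\m C_t$ be the set of these points and $X_t^+=X_t\cup\m C_t$. The pair $(a,b)$ is \emph{admissible} if $0\notin[a,b]$ and the critical points form finitely many non-degenerate circles, all with $0<t<1$ and $W<b-a$.

\begin{lem}\label{morse}
Let $(a,b)$ be admissible. If $t<t'$ and there is no critical time in $(t,t')$, then $X_t^+\subset X_{t'}$ is an equivariant homotopy equivalence. Up to equivariant homotopy, $X_t^+$ is obtained from $X_t$ by attaching the negative disc bundles of the circles in $\m C_t$.
\end{lem}

\begin{proof}
Put $K=b-a$, and $R=(S-a)/(K-W)$ on $\{W<K\}$. Then $X_t=X_0\cup\{R<t\}$, and $dR=dS_t/(K-W)$ at the points where $R=t$. So the critical points above are those of $R$ in $\{0\le R\le1\}$. By (PS), $R$ satisfies the Palais--Smale condition on any part of this set where $K-W$ is bounded away from zero.

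It remains to deal with the corner $\{W=K,\ S=a\}$. By admissibility and (PS), there is $\delta>0$ such that $\|dS_s\|\ge\delta$ for all $s\in[0,1]$ whenever $|W-K|\le\delta$ and $|S-a|\le\delta$. At such a point the covectors $dS_s$ form a segment, so there is a unit vector on which all of them are at most $-\delta$. Gluing these vectors to the normalized field $-\nabla R$ by a partition of unity, cutting off, and averaging over $S^1$, we get a bounded equivariant pseudo-gradient field for $R$. Its flow maps each $X_t$ into itself, and near the corner it decreases $R$ at a rate bounded away from zero. The usual deformation arguments therefore apply.

Near $\m C_t$, the set $X_t$ is a sublevel of $S_t$, so the last assertion is the usual handle attachment. The functional is only $C^{1,1}$ and twice Gateaux differentiable. This is enough, because on the normal fibres of a non-degenerate circle the linear hyperbolic field given by the Hessian is a pseudo-gradient near the origin, as in \cite{AS}.
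\end{proof}

\subsection{Appending loops}
We write $z*\sigma$ for the concatenation of two loops with the same base point, periods being added. A based homotopy of $\sigma$ changes the action of $z*\sigma$ by an amount independent of $z$. A constant loop can be appended or removed continuously, by letting its period tend to zero. We consider two situations:
\[
\text{(A)}\quad c<c_u(L),\qquad\qquad\text{(B)}\quad M\text{ is simply connected.}
\]

\begin{lem}\label{group}
In case {\rm(B)} there are $m\ge2$, a map $\beta:S^m\to M$ and a class $\alpha\in H^m(M;\Z)$ with $\alpha(\beta)\ne0$. There are also a topological group $G$, a based map $f:M\to G$, a field $\F$ and a class $y_0\in H_*(\Omega^2M;\F)$ of augmentation zero whose image $y$ in the Pontryagin ring $H_*(\Omega^2G;\F)$ is not nilpotent.
\end{lem}

\begin{proof}
The first assertion is the rational Hurewicz theorem.

If $m$ is even, let $G=K(\Z,m)$, let $f$ classify $\alpha$, and let $\F=\Q$. View $\beta$ as a map $S^{m-2}\to\Omega^2M$, and let $y_0$ be the image of the reduced fundamental class. Then $y$ is a non-zero element of $H_*(K(\Z,m-2);\Q)$. This is a polynomial ring, or a Laurent polynomial ring if $m=2$.

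If $m$ is odd, a non-zero multiple of $\alpha$ is induced by a map $g:M\to S^m$ \cite{Se}. Let $G=SO(m+1)$, and let $r:S^m\to G$ send $x$ to the product of the reflection in $x^\perp$ and a fixed reflection. The composition of $r$ with the projection $G\to S^m$ has degree $2$. Put $f=r\circ g$, translated so as to be based. The composition $S^m\to M\to G\to S^m$ has non-zero degree. For an odd prime $q$ not dividing it, this composition induces an automorphism of the ring $H_*(\Omega^2S^m;\F_q)$, which contains a polynomial generator of positive degree \cite{CLM}. Take $\F=\F_q$, and let $y_0$ be the image of this generator under $\Omega^2\beta$.
\end{proof}

In case (B), associate with $z\in\Lambda$ the loop $f_z(t)=f(z(0))^{-1}f(z(tT))$ in $\Omega G$. Let $\m E\to\Lambda$ be the fibration whose fibre over $z$ is the space of paths in $\Omega G$ from the constant loop to $f_z$. Pointwise multiplication on the right makes it a principal $\Omega^2G$-fibration. Write
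\[
\mathbf H_*(X,Y)=H_*(\m E|_X,\m E|_Y;\F),
\]
which is a module over $H_*(\Omega^2G;\F)$. In case (A), $\mathbf H_*$ means ordinary homology over any field, and $y=1$. In both cases put
\[
\m H(a,b)=\mathbf H_*\big(X_1(a,b),X_0(a,b)\big).
\]

\begin{prop}\label{depth}
In cases {\rm(A)} and {\rm(B)} there are $\epsilon,C,N>0$ with the following property. For every energy within $\epsilon$ of $c$, every weight of size at most $\epsilon$, and all $a<b$, the image of $\m H(a,b)\to\m H(a+C,b+C)$ is annihilated by $y^N$.
\end{prop}

\begin{proof}
Cover $M$ by open balls $B_1,\dots,B_N$ whose closures are embedded discs. For $U\subset M$ open, define $\m H_U(a,b)$ using only the loops with $z(0)\in U$. We first find $C_0$ such that the map
\[
\Theta:\m H_U(a,b)\to\m H_U(a+C_0,b+C_0),
\]
given by inclusion followed by multiplication by $y$, vanishes whenever $U$ lies in some $B_j$.

In case (A) there is a contractible loop with negative action. Iterating it and adding tails, we get loops $\sigma_x$ based at $x\in\overline{B_j}$ with $S(\sigma_x)\le-2$, together with based contractions, all continuous in $x$. For small $\epsilon$, the map $z\mapsto z*\sigma_{z(0)}$ lowers both $S$ and $S_1$ by at least $1$. The contractions give a homotopy from the identity to this map, which fixes the base point and raises $S$ and $S_1$ by less than a constant $C_0$. Repeating the homotopy more than $b-a$ times, we push everything into $\{S<a\}$, and still never raise $S$ or $S_1$ by more than $C_0$. So $\Theta=0$.

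In case (B), let $Y\to\Omega^2M$ be a map from a finite complex which carries $y_0$. Transporting the base point over $\overline{B_j}$, we get a compact family of smooth loops $\sigma(x,\eta,r)$ of period one based at $x$, for $x\in\overline{B_j}$, $\eta\in Y$ and $r\in[0,1]$. They are constant for $r=0,1$. Append a constant loop to $z$, run through the loops $z*\sigma(z(0),\eta,r)$, and remove the constant loop. This is a family of homotopies from the identity to itself, which fix the base point and raise $S$ and $S_1$ by less than a constant $C_0$.

In $\Omega G$, concatenation is naturally homotopic to the pointwise product. Hence the lift of this family to $\m E$ is a homotopy from the projection $Y\times\m E\to\m E$ to a map fibrewise homotopic to $(\eta,e)\mapsto e\cdot(f\circ\eta)$. In homology, the first map sends $y_0\times\xi$ to $0$ and the second sends it to $\pm\xi y$. So $\Theta=0$ again.

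Suppose now that $\Theta^r=0$ over $U=B_1\cup\dots\cup B_r$, for all $a<b$. Let $\xi$ be a class over $U\cup B_{r+1}$. Its Mayer--Vietoris boundary lies over a subset of $B_{r+1}$, and is killed by $\Theta$. Therefore $\Theta\xi$ is the sum of a class over $U$ and a class over $B_{r+1}$, and $\Theta^{r+1}\xi=0$. By induction $\Theta^N=0$ over $M$, and we take $C=NC_0$.
\end{proof}

\section{Lagrangian flow near a hyperbolic closed orbit}\label{sec-near}

\subsection{Cycles}
Let $\gamma$ be a primitive closed orbit with energy $c>e_0(L)$. Let $\m O(\gamma)$ be the set of orbits with energy $c$ whose projection is contained in $\pi(\gamma)$.

\begin{lem}\label{reverse}
Either $\m O(\gamma)=\{\gamma\}$, or $\m O(\gamma)=\{\gamma,\bar\gamma\}$, where $\bar\gamma$ is a closed orbit that runs once along the same curve in the opposite direction.
\end{lem}

\begin{proof}
The reversed curve lifts to an embedded circle $\bar\gamma\subset E_L^{-1}(c)$. The set $\pi(\gamma)$ is a finite union of compact embedded arcs. By Baire's theorem, an orbit over $\pi(\gamma)$ follows one of these arcs near each time in a dense set. At such a time it lies on $\gamma$ or on $\bar\gamma$. If it is not $\gamma$, it is thus contained in $\bar\gamma$. It equals $\bar\gamma$ because the flow has no fixed points.
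\end{proof}

If $\bar\gamma$ is an orbit, the ratio of the periods of $\gamma$ and $\bar\gamma$ is bounded above and below in terms of the extreme speeds on the level.

Let $\m O$ be a finite set of hyperbolic closed orbits. A \emph{connection} is a non-periodic orbit asymptotic to an element of $\m O$ in each time direction. A \emph{cycle} is a finite non-empty cyclic sequence of connections, each ending where the next one starts.

\begin{lem}\label{transverse}
If the orbits in $\m O(\gamma)$ are hyperbolic and have a cycle, then there are arbitrarily $C^\infty$-small potentials $u$ such that $L-u$ has a horseshoe with energy $c$.
\end{lem}

\begin{proof}
Let $z_1,\dots,z_r$ be the connections, and let $Z$ be the union of their projections and $\pi(\gamma)$. By Lemma~\ref{reverse}, each $\pi(z_i)$ contains an arc $I$ disjoint from $\pi(\gamma)$. Near $I$, the set $Z$ is a finite union of compact embedded arcs $J$. Choose $x_i$ in the interior of $I$, outside the relative boundaries of all the sets $I\cap J$. Then $Z$ coincides with $I$ near $x_i$. So there is a potential $q\ge0$, supported near the points $x_i$ and vanishing on $Z$, whose Hessian at each $x_i$ is positive definite normally to $Z$.

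The cycle persists for $L+\delta q$. Along $z_i$, consider the linearized flow on the tangent space of the level modulo the flow direction. At a time after the last visit to the support of $q$, the stable space does not depend on $\delta$. The unstable space is a curve of Lagrangian subspaces, whose derivative at $\delta=0$ is, up to sign, the quadratic form
\[
\xi\longmapsto\int\Hess q\,\big(d\pi\,\xi(t),d\pi\,\xi(t)\big)\,dt .
\]
Here $\xi(t)$ is the solution of the linearized equation. If the integral vanishes, then $d\pi\,\xi=h(t)\dot z_i$ on some interval. Since $dE_L(\xi)=0$, we get $\dot h\,\partial_{vv}L(\dot z_i,\dot z_i)=0$, so $\xi$ is a multiple of the flow direction. The form is therefore definite, and the two subspaces are transverse for small $\delta\ne0$. By the inclination lemma, a transverse cycle gives a transverse homoclinic orbit.
\end{proof}

\subsection{Closed orbits of bounded weight}
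Let $w\ge0$ be a potential that vanishes to infinite order on its zero set. Suppose that the set $\m O$ of orbits with energy $c$ lying over $\{w=0\}$ consists of finitely many hyperbolic closed orbits with non-zero action. These are also hyperbolic orbits of every $L+sw$. We say that $w$ is \emph{$K$-isolating} if there is no $s\in[0,1]$ for which $L+sw$ has a cycle of $\m O$ with $\int_\R w\,dt\le K$ along each connection.

\begin{lem}\label{isolation}
If $w$ is $K$-isolating, there are $T_0,\epsilon_0>0$ with the following property. For $s\in[0,1]$, every closed orbit of $L+sw$ with energy in $[c,c+\epsilon_0]$, period $T\ge T_0$ and $\int_0^Tw\,dt\le K$ is an iterate of the continuation of an element of $\m O$.
\end{lem}

\begin{proof}
Choose $\epsilon_0$ and disjoint compact neighborhoods $U_\gamma\subset TM$ of the orbits $\gamma\in\m O$ such that, for all $s$ and each energy in $[c,c+\epsilon_0]$, the continuation of $\gamma$ is the only orbit with that energy contained in $U_\gamma$. Let $U$ be their union. By compactness, after decreasing $\epsilon_0$ there are $\tau,\eta>0$ such that all these orbits $z$ satisfy
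\begin{equation}\label{cost}
(z(0),\dot z(0))\notin\operatorname{int}U\quad\Longrightarrow\quad\int_{-\tau}^{\tau}w(z(t))\,dt\ge\eta .
\end{equation}
In particular, an orbit of $L+sw$ with energy $c$ and $\int_\R w\,dt<\infty$ is a connection or belongs to $\m O$.

Suppose the lemma is false. Then there are closed orbits $z_j$ of $L+s_jw$, not contained in $U$, with $s_j\to s$, energies tending to $c$, periods $T_j\to\infty$ and $\int_0^{T_j} w\,dt\le K$. By \eqref{cost}, the times in $\R/T_j\Z$ at which $z_j$ is outside $U$ are covered by a bounded number of intervals of length $4\tau$. Passing to a subsequence, we group these times into a fixed number of clusters of bounded diameter, separated by gaps whose lengths tend to infinity.

Shifting a cluster to time zero and passing to the limit, we obtain a connection of $L+sw$ with $\int_\R w\,dt\le K$. During each gap, $z_j$ stays in a single $U_\gamma$. So these connections form a cycle, a contradiction.
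\end{proof}

\begin{prop}\label{window}
Let $w$ be $K$-isolating, $\gamma\in\m O$ and $\ell=S(\gamma)$. For every large $k$ there is a weight $W=\int w\,dt+\psi(T)$, with $\psi=0$ on $[0,k^2]$ and $\psi'$ as small as we wish, for which the following holds. Let $[a,b]\subset[k\ell-K,k\ell+K]$ with $b-a\le K$, and suppose that neither $a$ nor $b$ is the action of an iterate of an element of $\m O$. Then $(a,b)$ is admissible, and its critical circles are exactly the iterates of elements of $\m O$ with action in $(a,b)$. On these circles $W=0$, and all the $S_s$ have the same Hessian.
\end{prop}

\begin{proof}
Take $\psi'\le\epsilon_0$. A point critical at some time has $W\le K$ and $S\in[a,b]$. Since $|k\ell|\to\infty$, its period exceeds $T_0$ for large $k$. By Lemma~\ref{isolation} it is an iterate of a continuation of an element of $\m O$. The actions in $\m O$ are non-zero, so for small $\epsilon_0$ the ratio $|S|/T$ is bounded away from zero on these iterates. Thus $T=O(k)<k^2$. Hence $\psi'(T)=0$, the energy is exactly $c$, and the orbit is an iterate of an element of $\m O$.

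Conversely, such an iterate with action in $(a,b)$ has period $O(k)$. So $W$ vanishes there together with its first two derivatives, and the iterate is critical at time $(S-a)/(b-a)$. Non-degeneracy is Lemma~\ref{index}.
\end{proof}

\subsection{Comparison of two filtrations}\label{two}
In case (A) or (B), let $C$ be given by Proposition~\ref{depth}, and apply Proposition~\ref{window} with $K=C+2$. Put $\lambda=k\ell$. For a generic $\varrho\in(0,1)$, the numbers
\[
a=\lambda-C-\varrho,\qquad b=\lambda+\varrho
\]
give two admissible pairs $(a,b)$ and $(a+C,b+C)$. Denote their filtrations by $X_\bullet$ and $Y_\bullet$. The circles with action $\lambda$ are critical for them at times $t$ and $t'$ respectively, where $t'<t$.

\begin{lem}\label{survive}
Suppose that $\xi\in\mathbf H_d(X_t^+,X_0)$ has non-zero image in $\mathbf H_d(X_t^+,X_t)$, and that $\mathbf H_{d+1}(Y_1,Y_{t'}^+)=0$. Then $\xi$ has non-zero image in $\m H(a+C,b+C)$.
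\end{lem}

\begin{proof}
Since $t'<t$ and $W\ge0$, we have
\[
X_t=\{S<a\}\cup\{S_t<\lambda\}\ \subset\ \{S<a+C\}\cup\{S_{t'}<\lambda\}=Y_{t'} .
\]
The induced map $\mathbf H_*(X_t^+,X_t)\to\mathbf H_*(Y_{t'}^+,Y_{t'})$ is an isomorphism. Indeed, the critical circles and their Hessians are the same, so both groups are computed on the same negative disc bundles. Thus the image of $\xi$ in $\mathbf H_d(Y_{t'}^+,Y_0)$ is non-zero. By hypothesis, this group injects into $\mathbf H_d(Y_1,Y_0)$.
\end{proof}

\subsection{The standing hypothesis}\label{standing}
We shall prove Theorem~\ref{main} by contradiction, starting from:

\smallskip
\noindent(H) \emph{There is a $C^\infty$-open neighborhood of $0$ consisting of potentials $u$ such that $c>e_0(L-u)$ and $L-u$ has no horseshoe with energy $c$.}
\smallskip

Constants are potentials, so (H) remains true if $c$ is changed slightly. By Proposition~\ref{nonhyp}, it implies that all closed orbits with energy near $c$ are hyperbolic.

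Let $\gamma$ be a primitive closed orbit, and continue it in the energy. A reversed orbit at a sufficiently close energy can only be the continuation of a reversed orbit $\bar\gamma$ at energy $c$. By \eqref{deriv}, after an arbitrarily small change of $c$ the elements of $\m O(\gamma)$ have non-zero actions. Choose a $C^\infty$-small potential $w\ge0$ whose zero set is $\pi(\gamma)$, and which is flat there. By (H) and Lemma~\ref{transverse}, no $L+sw$ with $s\in[0,1]$ has a cycle of $\m O(\gamma)$. So \emph{$w$ is $K$-isolating for every $K$}.

\section{Lagrangian flow with only hyperbolic closed orbits}\label{sec-hyp}

Different iterates of an orbit with small index may cancel each other in homology. We therefore need orbits with large index.

\begin{prop}\label{large}
Assume {\rm(A)} or {\rm(B)}. Let $\epsilon>0$ be small, and suppose that all closed orbits with energy in $[c,c+\epsilon]$ are hyperbolic. Then, for every large prime $p$, there is a primitive closed orbit with energy $c'\in[c,c+\epsilon]$ such that $\int(L+c')\,dt>0$ along it and its index is a positive multiple of $p$.
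\end{prop}

\begin{proof}
We use coefficients in $\F_p$ with $p$ odd, and the weight $W=\epsilon T$. In case (A) we may assume that $M$ is orientable. Indeed, a primitive orbit of the orientation cover projects to the first or second iterate of a primitive orbit.

\smallskip
\emph{Step 1: an equivariant cycle that dies.}
In case (A), let $m=n+1$, let $\zeta=[M]$, and let $\alpha\in H^m(M)$ be the dual class. In case (B), take $m$, $\alpha$ and $\zeta=\beta_*[S^m]$ from Lemma~\ref{group}. For large $p$ we have $\alpha(\zeta)\ne0$ in $\F_p$. Put
\[
\kappa=\begin{cases}1&m\text{ even},\\2&m\text{ odd},\end{cases}\qquad D=\kappa p,\qquad j=\frac{D-1-m}2 .
\]
Since $m\ge2$, we have $m\ge\kappa$. Regard $M$ as the set of constant loops with a small period. Then $\zeta_j=\zeta\times[\mathbb{CP}^j]$ is an $S^1$-equivariant cycle of degree $D-1$. We claim that it vanishes in $H^{S^1}_{D-1}(\Lambda,\{S<0\})$.

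In case (A), letting $b\to\infty$ in Proposition~\ref{depth} shows that the maps $H_*(\Lambda,\{S<a\})\to H_*(\Lambda,\{S<a+C\})$ vanish for all $a$. By the Gysin sequence and induction on the degree, the same holds in equivariant homology of degree at most $D$, with a larger constant. Starting from a very negative $a$, we get the claim.

In case (B) it suffices, by naturality, to consider $M=S^m$. By the splitting theorem of G.~Carlsson and R.~Cohen \cite{CC},
\[
H^{S^1}_*(\Lambda(S^m),\mathrm{pt})\cong\bigoplus_{k\ge1}H_{*-k(m-1)}(\Z_k;\F_p^{\pm}),
\]
where the generator of $\Z_k$ acts on $\F_p^\pm$ by $(-1)^{(k-1)(m-1)}$. If $p\mid k$, the summand starts in degree at least $p(m-1)\ge D$. If $p\nmid k$, it lies in degree $k(m-1)$, and it vanishes when $m$ and $k$ are both even. So the non-zero summands with $p\nmid k$ have degree congruent to $m-1$ modulo $2$, whereas $D-1\equiv m$. The group is therefore zero in degree $D-1$. Since $\zeta_j$ maps to zero in the equivariant homology of a point, the claim follows.

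\smallskip
\emph{Step 2: the filtration.}
Let $\vartheta$ be the $1$-form $\partial_vL(\cdot,0)$. Since $c>e_0(L)$, we have $L+c\ge\vartheta(v)+2\mu|v|$ for some $\mu>0$. On short loops, $\oint\vartheta=O(\mathrm{length}^2)$. Hence $S\ge\mu\cdot\mathrm{length}$ on the loops of length at most some small $r$.

For $0<a<\mu r$, the loops of length less than $r$ therefore form an open and closed subset $\m B$ of $X_0=\{S<a\}$. It is disjoint from $\{S<0\}$. Embed $M$ in a Euclidean space. Projecting the mean value of a loop back to $M$ gives an invariant map $\m B\to M$, along which we pull back $\alpha$. Let $\chi$ generate $H^2(BS^1)$, and let $A\in H^{D-1}_{S^1}(X_0)$ be equal to $\alpha\chi^j$ on $\m B$ and to zero elsewhere.

We have $A(\zeta_j)\ne0$. By Step 1, for large $b$ the cycle $\zeta_j$ is homologous in $X_1(a,b)$ to a cycle in $\{S<0\}$. So $A$ does not extend to $X_1$, that is,
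\begin{equation}\label{obstruction}
\delta A\ne0\quad\text{in }H^D_{S^1}(X_1,X_0).
\end{equation}

The points critical at time $t$ are closed orbits with energy $c+t\epsilon$. The closed orbits with energy in $[c,c+\epsilon]$ lie on countably many smooth one-parameter families. So, for almost every $(a,b)$, there is no critical point with $t\in\{0,1\}$ or with $W=b-a$. Along each family, $\frac d{dt}S_t=W$ by \eqref{deriv}, and $W<b-a$ at a critical point. Thus the critical circles are isolated, and by (PS) they are finite in number. Hence we can take $(a,b)$ admissible.

Suppose that some critical circle is an iterate $\gamma^k$ of a primitive orbit, with $p\nmid k$ and index $D$. Then $p$ divides $\ind(\gamma)$ by Lemma~\ref{index}, and the action is positive, so we are done. We assume that there is no such circle, and contradict \eqref{obstruction}.

\smallskip
\emph{Step 3: restriction to the fixed set.}
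For an invariant set $Y$, let $Y'$ be the fixed set of $\Z_p\subset S^1$. Put $\nu=\kappa(p-1)/2$ and
\[
h^*(Y,Z)=H^*(Y',Z')\otimes\chi^\nu\F_p[\chi].
\]
Define $\rho$ as the composition
\[
H^*_{S^1}(Y,Z)\to H^*_{\Z_p}(Y',Z')=H^*(Y',Z')\otimes\F_p[\chi,\theta]/(\theta^2)\to h^*(Y,Z).
\]
Here $\deg\theta=1$, and the last arrow discards the multiples of $\theta$ and the powers of $\chi$ below $\nu$. The map $\rho$ is compatible with the long exact sequences. We claim that, for the pair $(X_1,X_0)$,
\begin{equation}\label{five}
\rho\text{ is surjective in degree }D-1\text{ and injective in degree }D .
\end{equation}
By the five lemma and Lemma~\ref{morse}, it is enough to check \eqref{five} for the pair $P$ formed by the negative disc bundle and sphere bundle of one circle $S^1\cdot\gamma^k$, with $\gamma$ primitive. If $\iota$ is its index, then $H^*_{S^1}(P)=H^{*-\iota}(B\Z_k)$, with coefficients twisted by the orientation.

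If $p\nmid k$, then $h^*(P)=0$. Also $H^D_{S^1}(P)=0$, because $\iota\ne D$.

If $p\mid k$, the fixed subbundle is the negative bundle of $\gamma^{k/p}$. If $e$ is its rank, then $\iota=pe$ by Lemma~\ref{index}. Its complement is a sum of complex lines on which $\Z_p$ acts non-trivially. So the two bundles are both orientable or both non-orientable. In the second case $H^*_{S^1}(P)$ and $h^*(P)$ vanish.

In the orientable case, $H^*(B\Z_k)$ is the free $\F_p[\chi]$-module generated by $1$ and by a class restricting to a generator of $H^1$ of the circle. The Euler class of the complement is a non-zero multiple of $\chi^{(p-1)e/2}$. Hence restriction, followed by setting $\theta=0$, is an isomorphism
\[
H^*_{S^1}(P)\ \cong\ H^*(P')\otimes\chi^{(p-1)e/2}\,\F_p[\chi],
\]
where $H^*(P')$ lies in degrees $e$ and $e+1$. If $e>\kappa$, both $H^*_{S^1}(P)$ and $h^*(P)$ vanish in degrees at most $D$. If $e\le\kappa$, then $\rho$ is surjective. Moreover $D\equiv\kappa$ modulo $2$, so the first factor of an element of degree $D$ has degree at most $\kappa$. Its power of $\chi$ is then at least $\nu$, and $\rho$ is injective in degree $D$. This proves \eqref{five}.

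\smallskip
Finally, $j<\nu$ because $m\ge\kappa$, so $\rho(A)=0$. Then $\rho(\delta A)=0$, and \eqref{five} gives $\delta A=0$. This contradicts \eqref{obstruction}.
\end{proof}

\section{Tonelli Lagrangians on low energy levels}\label{sec-low}

\begin{prop}\label{low}
If $e_0(L)<c<c_u(L)$, then {\rm(H)} fails.
\end{prop}

\begin{proof}
Assume (H), and take $\epsilon$ and $C$ from Proposition~\ref{depth} with coefficients in $\F_2$. Apply Proposition~\ref{large} on a much smaller energy interval. After a small change of $c$, we get a primitive orbit $\gamma$ with period $T$, action $\ell>0$ and index $i\ge p\ge3$. If the reversed orbit $\bar\gamma$ exists, denote its data by $\bar T$, $\bar\ell$ and $\bar\imath$.

The ratio $\bar T/T$ has a positive lower bound independent of $p$. So, for large $p$, if $\bar\imath\in\{1,2\}$ then $\bar T/\bar\imath>T/i$. By \eqref{deriv}, a further small change of $c$ ensures that $\bar\ell\ne0$, and that
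\begin{equation}\label{ratio}
\bar\imath\in\{1,2\}\quad\Longrightarrow\quad\bar\ell/\bar\imath\ne\ell/i .
\end{equation}

Let $K=C+2$. We claim that there are arbitrarily large $k$ such that every iterate $z$ of an element of $\m O(\gamma)$ satisfies
\begin{equation}\label{separate}
|S(z)-k\ell|\le K\ \text{ and }\ |\ind(z)-ki|\le2\quad\Longrightarrow\quad S(z)=k\ell .
\end{equation}
For iterates of $\gamma$ this holds because $i\ge3$. For iterates of $\bar\gamma$, the two inequalities are incompatible for large $k$ unless $\bar\imath>0$ and $\bar\ell/\bar\imath=\ell/i$. In that case $\bar\imath\ge3$ by \eqref{ratio}. Taking $k$ divisible by $\bar\imath$ then forces $\ind(z)=ki$, and so $S(z)=k\ell$.

Choose $w$ as in \S\ref{standing}, and a weight of size at most $\epsilon$ as in Proposition~\ref{window}. Consider the filtrations of \S\ref{two}, and put $d=ki$. A critical circle of index $\iota$ contributes to homology only in degrees $\iota$ and $\iota+1$. So \eqref{separate} and Lemma~\ref{morse} give
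\[
H_{d-1}(X_t,X_0)=0,\qquad H_{d+1}(Y_1,Y_{t'}^+)=0 .
\]
The circle of $\gamma^k$ gives a non-zero class in $H_d(X_t^+,X_t)$. By the first equality, it lifts to $H_d(X_t^+,X_0)$, and so defines a class in $\m H(a,b)$. By Lemma~\ref{survive}, its image in $\m H(a+C,b+C)$ is non-zero. This contradicts Proposition~\ref{depth}.
\end{proof}

\section{Tonelli Lagrangians on high energy levels}\label{sec-high}

In this section $c>c_u(L)$.

\subsection{Simply connected manifolds}

\begin{prop}\label{simply}
If $M$ is simply connected and $c>c_u(L)$, then {\rm(H)} fails.
\end{prop}

\begin{proof}
Assume (H), and take $\epsilon$, $C$ and $N$ from Proposition~\ref{depth}. Closed orbits with bounded period and energy near $c$ have bounded index. So Proposition~\ref{large} gives, after a small change of $c$, a primitive orbit $\gamma$ with period as large as we wish. Every closed curve of period $T$ has action at least $(c-c_u(L))T$. We may therefore assume that the actions $\ell$ of $\gamma$, and $\bar\ell$ of $\bar\gamma$ if it exists, exceed $4(C+2)$.

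There are arbitrarily large odd $k$ such that the distance from $k\ell$ to $\bar\ell\,\Z$ is either zero or at least $\bar\ell/4$. To see this, note that the closure of $\{k\ell/\bar\ell:k\text{ odd}\}$ in $\R/\Z$ is a coset of a closed subgroup. It can lie inside $(-\frac14,\frac14)$ only if the subgroup is trivial, and then $\ell/\bar\ell$ is an integer.

For such a $k$, choose $w$ and the weight as in the previous proof. All the critical circles of the two filtrations of \S\ref{two} have action $k\ell$. So $\mathbf H_*(X_t,X_0)=0$ and $\mathbf H_*(Y_1,Y_{t'}^+)=0$.

The negative bundle of $\gamma^k$ is orientable, because its monodromy is given by an element of $\Z_k$ and $k$ is odd. The circle of $\gamma^k$ is null-homotopic in $\Lambda$, because $\gamma^k$ is contractible, so $\m E$ is trivial over it. Hence $\mathbf H_*(X_t^+,X_0)=\mathbf H_*(X_t^+,X_t)$ contains a free $H_*(\Omega^2G;\F)$-module with a generator $\xi$. Since $y$ is not nilpotent, $\xi y^N\ne0$. By Lemma~\ref{survive}, $\xi y^N$ has non-zero image in $\m H(a+C,b+C)$. This contradicts Proposition~\ref{depth}.
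\end{proof}

\subsection{Manifolds with non-trivial fundamental group}
For $c>c_u(L)$, every non-trivial free homotopy class contains a closed orbit with energy $c$ that minimizes $S$ in the class \cite{CIPP,Ab}. If it is hyperbolic, the underlying primitive orbit has index zero, by Lemma~\ref{index}.

\begin{lem}\label{zero}
Let $C,d\ge1$, let $w$ be $(C+2)$-isolating, and let $\gamma\in\m O$ have index zero and action $\ell$. For large $k$, take the weight of Proposition~\ref{window}, and let $Z$ be the path component of $\gamma^k$ in $\{S_1<k\ell+C\}$. Then:
\begin{itemize}
\item[(i)] $Z$ contains no other iterate of $\gamma$;
\item[(ii)] every sphere of dimension at most $d$ in $Z$, based at $\gamma^k$, is based homotopic in $\Lambda$ to a sphere in $S^1\cdot\gamma^k$.
\end{itemize}
\end{lem}

\begin{proof}
Take generic $a\in(k\ell-1,k\ell)$ and $b\in(k\ell+C,k\ell+C+1)$. The critical circles of $(a,b)$ are high iterates of elements of $\m O$. For large $k$, their indices are zero or at least $d+2$, by Lemma~\ref{index}. By Lemma~\ref{morse}, $X_1$ is obtained up to homotopy from the disjoint union of $X_0$ and the circles of index zero by attaching disc bundles of rank at least $d+2$. These attachments neither join components nor change the homotopy groups up to dimension $d$. Since $Z\subset X_1$, both assertions follow.
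\end{proof}

The loops to which we apply this lemma are obtained from $\gamma^k$ by replacing a bounded number of turns with curves from a fixed compact family. Their periods are $O(k)$, and $w$ vanishes along $\gamma$. So they satisfy $S_1<k\ell+C$ with $C$ independent of $k$. We then say that they have \emph{bounded excess}.

\begin{prop}\label{nonsimply}
Let $\pi_1(M)\ne1$ and $c>c_u(L)$. If {\rm(b)} or {\rm(c)} of Theorem~\ref{main} holds, then {\rm(H)} fails.
\end{prop}

\begin{proof}
Assume (H). In each of the following three cases we choose a primitive orbit $\gamma$ of index zero, and then adjust $c$ and choose $w$ as in \S\ref{standing}.

\smallskip
\emph{Case 1: $\pi_1(M)$ has torsion.}
Let $\gamma$ be the primitive orbit underlying a minimizer in a non-trivial class of finite order. Some iterate $\gamma^r$ is contractible. A based contraction of $r$ turns gives a path from $\gamma^k$ to $\gamma^{k-r}$ with bounded excess. This contradicts Lemma~\ref{zero}(i).

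\smallskip
\emph{Case 2: some $g\ne1$ has a non-cyclic centralizer.}
Let $\sigma=\gamma^r$ be a minimizer in the class of $g$, with $\gamma$ primitive, and base $\pi_1(M)$ at $\gamma(0)$. There is a based loop $\eta$ whose class commutes with $[\sigma]$ and is not a power of $[\gamma]$. Fix a based homotopy from $\eta^{-1}*\sigma$ to $\sigma*\eta^{-1}$. Applying it $k$ times, we get a path of based loops with bounded excess:
\[
\sigma^k\ \rightsquigarrow\ \eta*\eta^{-1}*\sigma^k\ \rightsquigarrow\ \eta*\sigma*\eta^{-1}*\sigma^{k-1}\ \rightsquigarrow\ \cdots\ \rightsquigarrow\ \eta*\sigma^k*\eta^{-1}.
\]
We close it by sliding the base point along $\eta$ while retracting the tail. This gives a loop in $\Lambda$, based at $\gamma^{rk}$, along which the base point describes $\eta$. Along a loop in $S^1\cdot\gamma^{rk}$, the base point describes a power of $\gamma$. This contradicts Lemma~\ref{zero}(ii).

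\smallskip
\emph{Case 3: $\pi_1(M)$ is torsion-free with cyclic centralizers, and $M$ is not aspherical.}
Let $\Gamma=\langle g\rangle$ be the centralizer of a non-trivial element. It is then the centralizer of each of its non-trivial elements. If $h\Gamma h^{-1}\cap\Gamma\ne1$, then $h$ normalizes $\Gamma$, so $h^2\in\Gamma$, and so $h\in\Gamma$.

Let $\gamma$ be a minimizer in the class of $g$. It is primitive, since $g$ is not a proper power. By the previous paragraph, each element of $\m O=\m O(\gamma)$ has exactly one lift to $V=\tilde M/\Gamma$ that stays in a compact set. This lift is closed, and we denote it by the same letter.

Let $j\ge2$ be the least integer with $\pi_j(M)\ne0$. Choose a smooth based sphere $\beta:S^j\to\tilde M$ with non-zero class in $H_j(\tilde M;\Z)$. View it as a family of based loops $\sigma_\omega$ in $V$, for $\omega\in S^{j-1}$. The loops $\gamma^k*\sigma_\omega$ define a $(j-1)$-sphere $\Sigma_k$ based at $\gamma^k$, with excess less than some $C\ge1$. Put $K=C+2$.

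Let $B\subset V$ be a large compact connected domain with smooth boundary, containing $\gamma$ and $\beta$ in its interior. Let $V_B$ be its double. If $V$ is compact, we simply take $V_B=V$. Extend $L$ from $B$ to a Tonelli Lagrangian $L_B$ on $V_B$ with $e_0(L_B)<c$. Choose $w_B\ge0$ on $V_B$, flat on its zero set, such that $w_B\ge w$ on $B$, $w_B=w$ on $B$ minus a thin collar of $\partial B$, and $w_B>0$ outside the interior of $B$. The orbits with energy $c$ over $\{w_B=0\}$ are exactly those of $\m O$.

We claim that $w_B$ is not $K$-isolating. Let $\tilde V_B$ be the infinite cyclic cover induced by the folding map $V_B\to B\subset V$, and let $\tau$ be the deck transformation given by $g$. The group $H=H_j(\tilde V_B;\Z)$ is a finitely generated $\Z[\tau^{\pm1}]$-module. The class $[\beta]\in H$ is non-zero, because $\tilde V_B$ maps to $\tilde M$. Finitely generated modules over this ring are residually finite. So $[\beta]$ survives in a finite quotient, on which some power $\tau^{k_0}$ acts trivially.

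For every multiple $k$ of $k_0$ we thus have $[\beta]\notin(1-\tau^k)H$. By the Wang sequence, $[\beta]\ne0$ in $H_j(\tilde V_B/\tau^k)$. The loops of $\Sigma_k$ lift to closed loops in $\tilde V_B/\tau^k$, and sweep out the class $\pm[\beta]$. A sphere in $S^1\cdot\gamma^k$ sweeps out the zero class, since $j\ge2$. So the conclusion of Lemma~\ref{zero}(ii) fails in $\Lambda(V_B)$ for all these $k$, which proves the claim.

Consequently, for some $s_B\in[0,1]$, the Lagrangian $L_B+s_Bw_B$ has a cycle of $\m O$ with $\int w_B\,dt\le K$ on each connection. The constant $K$ does not depend on $B$. Let $B$ exhaust $V$. Along a subsequence, $s_B\to s$ and all the cycles pass through the same $\gamma_0\in\m O$.

Parametrize a connection leaving $\gamma_0$ so that at time zero it is on the boundary of a fixed size local unstable manifold. A subsequence converges to an orbit of $L+sw$ on $V$, different from $\gamma_0$, which is backward asymptotic to $\gamma_0$ and has $\int w\,dt\le K$. By \eqref{cost}, its projection to $M$ is a connection starting at $\gamma_0$. In the same way we get a connection of $L+sw$ ending at $\gamma_0$. Since $\m O$ has at most two elements, one of these connections is homoclinic or the two form a cycle. This contradicts \S\ref{standing}.
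\end{proof}

\subsection{Proof of the theorems}

\begin{proof}[Proof of Theorem~\ref{main}]
If the conclusion is false, then (H) holds. If $c\le c_u(L)$, we decrease $c$ slightly and contradict Proposition~\ref{low}. Otherwise (b) or (c) holds, and we contradict Proposition~\ref{simply} or Proposition~\ref{nonsimply}.
\end{proof}

For Theorem~\ref{entropy} we also need the Lagrangian version of a classical fact about geodesic flows \cite{Man}.

\begin{lem}\label{growth}
If $\pi_1(M)$ has exponential growth and $c>c_u(L)$, then $h_{top}(L,c)>0$.
\end{lem}

\begin{proof}
Fix $c'\in(c_u(L),c)$. Points of $\tilde M$ at distance $d$ are joined by a unit speed geodesic, whose actions for $L+c$ and $L+c'$ are at most $C_1d$. Closed curves in $\tilde M$ have non-negative $(L+c')$-action. So every curve of duration $T$ between these points has $(L+c)$-action at least $(c-c')T-C_1d$. By Tonelli's theorem, distinct points are therefore joined by a free time minimizer. It has energy $c$ and duration at most $C_2d$.

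For some $h>0$ and all large $R$, at least $e^{hR}$ points of a deck orbit lie within distance $R$ of one of them, say $x$. Among the minimizers from $x$ to these points, at least a fraction $1/(C_2R+1)$ have durations in a common interval $[T,T+1]$ with $T\le C_2R$. Since speeds are bounded, a fixed fraction of these are at mutual distance at least $1$ at time $T$. They all start at $x$. So their projections to $M$ are $(\delta,T)$-separated for every small $\delta$, and $h_{top}(L,c)\ge h/C_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{entropy}]
Let $\m T$ be the set of potentials $u$ with $e_0(L-u)<c$ for which $L-u$ has a horseshoe with energy $c$. It is $C^2$-open. If (b) or (c) holds, it is $C^\infty$-dense, by Theorem~\ref{main} applied to each $L-u$.

Otherwise $M$ is aspherical, and $\pi_1(M)$ is torsion-free with cyclic centralizers. Suppose it had polynomial growth. By Gromov's theorem \cite{Gro}, some non-trivial element would be central in a subgroup of finite index. Then $\pi_1(M)$ would be torsion-free and virtually cyclic, hence equal to $\Z$. This is impossible for a closed aspherical manifold of dimension at least two.

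As $M$ is not exceptional, the growth is exponential. The set $\m T\cup\{u:c_u(L-u)<c\}$ is $C^2$-open, and it is $C^\infty$-dense by Theorem~\ref{main}(a). The entropy is positive on it by Lemma~\ref{growth}.
\end{proof}

\end{document}
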